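# Convergence of Locally Generated Directed Trees to the Brownian Web

Claude

*Autonomous unpublished manuscript*

## Abstract

The Brownian web is the scaling limit of coalescing random walks on $\mathbb Z$. Newman, Ravishankar and Sun showed that this remains true when the walks can cross. Convergence has since been proved for a number of dependent systems, each time by means of a Markov or renewal structure special to the model. We prove a general universality theorem. Let every site of $\mathbb Z^2$ send an arrow to the next row, according to any translation invariant function of i.i.d. labels. If the range of this function has a finite third moment, in a weak sense, and the arrows form a single tree, then the tree converges to the Brownian web. Paths may cross, and no ellipticity, symmetry, Markov property or rate of coalescence is assumed. The exponent three is optimal. We also show that arbitrarily weak independent noise forces the arrows to form a single tree, and we find the exact decay of the density of paths.

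# 1. Introduction and Results

Coalescing Brownian motions started from all points of space-time were constructed by Arratia [A] and by Tóth and Werner [TW]. Fontes, Isopi, Newman and Ravishankar [FINR] named this object the Brownian web and set up a theory of weak convergence to it. The first convergence theorem with crossing paths, for independent steps with five moments, appears in Sun's thesis [S] and in [NRS]. Belhaouari, Mountford, Sun and Valle [BMSV] reduced the requirement to $3+\epsilon$ moments.

The web is expected to be the limit of any planar directed tree produced by a local mechanism. This has been confirmed for a drainage network with crossings [CV], for rightmost paths in oriented percolation [SS], for walks on the oriented percolation backbone [BGS], and for the directed spanning forest [CSST], among others. See the survey [SSS]. These proofs first identify a Markov or renewal structure, and then use it to bound the tail of the coalescence time.

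For a general dependent environment even a single path is difficult. Laws of large numbers are proved in [HSS] without ellipticity, and in [BHT] for nearest-neighbour walks under polynomial mixing. The central limit theorem of [ABBT] assumes uniform ellipticity and a random Markov property of the environment.

Our main result is that locality and almost sure coalescence suffice. The velocity, the Gaussian fluctuations, the positivity of the variance and the diffusive rate of coalescence all follow from these two properties.

## 1.1 Directed trees and voter models

Let $(U_z)_{z\in\mathbb Z^2}$ be i.i.d. *labels* in a standard Borel space. We write $z=(x,t)$, with $t$ the time. A *field* is a family of integer-valued random variables
$$\xi(z)=F\big((U_{z+y})_{y\in\mathbb Z^2}\big)$$
with $F$ measurable. Its *paths*, one from each site, follow the rule
$$X_{t+1}=X_t+\xi(X_t,t).$$
Paths may jump over each other, and they stay together once they meet. They are the ancestral lines of a voter model, run in the opposite time direction, in which $(x,t)$ copies the opinion of $(x+\xi(x,t),t+1)$.

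A field has *range $r$* if $|F|\le r$ and $F$ depends only on the labels with $|y|_\infty\le r$. Put
$$f(r)=\inf_{\xi'\text{ of range }r}\mathbb P\big(\xi\ne\xi'\text{ somewhere in }[0,r)^2\big).$$
Our two hypotheses are locality and coalescence.

**(L)** $\ \sum_k 2^kf(2^k)<\infty$.

**(C)** Any two paths meet almost surely.

Suppose that $\xi(0)$ can be read off from the labels within a random distance $R\ge|\xi(0)|$. Then $f(r)\le r^2\,\mathbb P(R>r)$, so (L) holds whenever $\mathbb E R^3<\infty$. Condition (L) also allows arrows that no finite window determines. An example is the field of [BGS], whose arrows depend on which sites are connected to infinity in supercritical oriented percolation.

## 1.2 Brownian web

We use the space of [FINR]. A continuous path $\pi$ with starting time $t_\pi$ is extended to earlier times by the constant $\pi(t_\pi)$. The distance between two paths is
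$$|\tanh t_\pi-\tanh t_{\pi'}|\ \vee\ \sup_t\frac{|\tanh\pi(t)-\tanh\pi'(t)|}{1+|t|}.$$
Let $\mathcal H$ be the space of compact subsets of the completed path space, with Hausdorff metric $d_{\mathcal H}$.

The Brownian web $\mathcal W\in\mathcal H$ is the closure of a family of standard coalescing Brownian motions started from a countable dense subset of $\mathbb R^2$. It is almost surely compact, and its law does not depend on the subset [FINR]. Its paths started by time $s$ occupy at time $s+t$ a set of intensity $1/\sqrt{\pi t}$.

## 1.3 Convergence criteria and main result

Given $v\in\mathbb R$ and $\sigma>0$, interpolate the paths of $\xi$ linearly and apply the map
$$(x,t)\mapsto\Big(\frac{x-vt}{\sigma L},\frac t{L^2}\Big).$$
Let $\mathcal X_L$ be the closure of the resulting set of paths. For a finite set $\Gamma\subset\mathbb R^2$, let $\mathcal X_L(\Gamma)$ consist of the paths started from the points of $\Gamma$, rounded to the rescaled lattice. We use the following variants of the criteria in [FINR, S].

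**(T)** For all $N,\epsilon>0$ there are $N'>N+1$ and $\delta>0$ such that, for large $L$, the following hold in the time window $[-N-2,N+2]$ with probability at least $1-\epsilon$.

1. No path visits both $\{|x|\le N\}$ and $\{|x|\ge N'-1\}$.
2. A path lying in $\{|x|\le N'+1\}$ at time $t$ moves by at most $\epsilon$ during $[t-3\delta,t+3\delta]$.

**(I)** For every finite $\Gamma$, the paths of $\mathcal X_L(\Gamma)$ converge jointly in law to coalescing Brownian motions.

**(E)** For every $\epsilon>0$ there is a finite $\Gamma$ with $\limsup_L\mathbb P\big(d_{\mathcal H}(\mathcal X_L,\mathcal X_L(\Gamma))>\epsilon\big)\le\epsilon$.

The bound in (E) persists when $\Gamma$ is enlarged, and finite families of Brownian paths approximate $\mathcal W$. Hence (I) and (E) imply convergence to $\mathcal W$. Condition (T) is used to prove (E).

**Theorem 1.1.** *If a field satisfies (L) and (C), then there are $v\in\mathbb R$ and $\sigma\in(0,\infty)$ such that $\mathcal X_L$ converges in distribution to the Brownian web as $L\to\infty$.*

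**Remark 1.2.** Condition (L) cannot be relaxed to $f(r)=O(1/r)$. Take i.i.d. symmetric arrows with full support and $\mathbb P(|\xi|>r)\asymp r^{-3}$. Then $f(r)=O(1/r)$, and (C) holds by recurrence. But an $L\times L^2$ box contains a jump longer than $L$ with probability bounded away from zero, so tightness fails.

Nor can (C) be omitted. A constant field gives parallel lines, and simple random walks on all of $\mathbb Z^2$ give two independent webs. We do not classify the fields for which (C) fails, but Theorem 4.1 shows that arbitrarily weak noise restores it.

The proof uses approximations of $\xi$ of range $2^k$, and lets the level $k$ change along a path. Lowering the level near a given time separates the past from the future, with an error that does not depend on the scale from which we descend. Condition (C) is then applied at one fixed scale, and this yields estimates that are uniform over all larger scales.

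We combine this device with several known ideas: multiscale renormalization, Nagaev's spectral method [N], the density recursion of Bramson and Griffeath [BG], and a chaining argument modelled on [BMSV].

# 2. Path Estimates

Throughout Chapters 2 and 3 we assume (L) and (C). We write $r_k=2^k$, and measure distances in $\mathbb Z^2$ in the supremum norm. Let $\mathcal G_t$ be generated by the labels in rows up to $t$. Estimates conditional on $\mathcal G_t$ hold for *every* value of these labels. Constants $C,c>0$ do not depend on levels, times or conditioning.

We first choose approximations that obey a deterministic speed limit. A *loose path* of a field $\xi$ may take, at each site $z$, any of the steps $-1,0,1,\xi(z)$.

**Lemma 2.1.** *Under (L) there are an integer $V\ge1$, fields $\xi_k$ and stationary random sets $D_k\subset\mathbb Z^2$ with the following properties.*

*(a) $\xi_k(z)$ depends on the labels within distance $r_k$ of $z$, and $\{z\in D_k\}$ on those within distance $2r_k$. We have $\xi_k=\xi_{k+1}$ off $D_k$, and $\xi_k(z)\to\xi(z)$ almost surely.*

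*(b) A loose path of $\xi_k$ moves by at most $Vr_k$ in $r_k$ or fewer steps.*

*(c) The numbers $f_k=\mathbb P(D_k\cap[0,r_k)^2\neq\emptyset)$ satisfy $\sum_kr_kf_k<\infty$.*

**Proof.** Add $r^{-2}$ to $f(r)$. For each dyadic $r$ we can then choose a field $\xi^{(r)}$ of range $r$ that differs from $\xi$ in a given $r\times r$ square with probability at most $f(r)$.

For dyadic $\ell$ and $W\ge\ell$, tile $\mathbb Z^2$ by cells of width $W$ and height $\ell$. Call a cell *fast* if some loose path with at most $\ell$ steps, each of size at most $\ell$, starts in it and moves by more than $W$. Let $g(\ell,W)$ be the probability of this event for $\xi$. The event depends only on arrows in the cell and the adjacent cells. For a field of range $\ell$, cells whose indices are at mutual distance at least $5$ are therefore independently fast.

We claim that for dyadic $M\ge2$,
$$g(M\ell,(M+8)W)\le CM^4\Big(g(\ell,W)+\frac W\ell f(\ell)\Big)^2+CM^2\frac W\ell f(\ell).\tag{2.1}$$
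The event on the left involves at most $CM^2$ small cells. Outside an event whose probability is bounded by the right side, $\xi=\xi^{(\ell)}$ on these cells and all the fast ones lie in one $5\times5$ block. Consider a loose path of at most $M\ell$ steps. It moves by at most $6W$ between its first entrance into the block and its last exit, and by at most $(M+2)W$ in the remaining time. This proves (2.1).

Start from a large dyadic $\ell_0$ and $W_0=\ell_0^2$. Set $M_j=2^{j+1}$, $\ell_{j+1}=M_j\ell_j$ and $W_{j+1}=(M_j+8)W_j$. Then $W_j/\ell_j\le V_0:=\lceil e^8\rceil\ell_0$. Put $\eta=\sup\{rf(r):r\ge\ell_0\text{ dyadic}\}$, which is small when $\ell_0$ is large. We have
$$(W_j/\ell_j)f(\ell_j)\le C\eta2^{-j^2/2}$$
with an absolute constant $C$. Since $g(\ell_0,W_0)=0$, induction in (2.1) gives $g(\ell_j,W_j)\le\sqrt\eta\,2^{-j^2/4}$. For dyadic $r\in[\ell_j,\ell_{j+1})$, a union bound over cells now yields
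$$g(r,V_0r)\le CM_j^2\big(g(\ell_j,W_j)+f(\ell_j)\big)\le Cr^{-1/3}.$$
The same bound holds for the field $\xi^{(r)}$.

Let $W=V_0r$. Call a site *bad* if a loose path of $\xi^{(r)}$ from it moves by more than $32W$ within $r$ steps. Such a path visits four fast cells at mutual index distance at least $5$. So a given $r\times r$ square contains a bad site with probability at most $Cr^{-4/3}$.

Replace $\xi^{(r)}$ by $0$ within distance $32W$ of every bad site. A loose path of the new field is a loose path of the old one. If it moved by more than $32W$ within $r$ steps, its starting site would be bad. All its steps would then have size at most $1$, a contradiction.

The new field has range at most $65V_0r$. Fix $s$ with $2^s\ge65V_0$. Let $\xi_k$ be the field just built from $r=2^{k-s}$, and let $\xi_k=0$ if $2^{k-s}<\ell_0$. Then (b) holds with $V=32V_0$. Moreover $\xi_k$ differs from $\xi$ in a given square of side $r_k$ with probability at most $C(f(r)+r^{-4/3})$. Taking $D_k=\{\xi_k\ne\xi_{k+1}\}$ gives (a) and (c). ∎

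We write $\xi_\infty=\xi$ and
$$\varepsilon_k=\sum_{j\ge k}r_jf_j\ \longrightarrow\ 0.$$

A *schedule* is a sequence of levels $\kappa_0,\dots,\kappa_\tau$ with $|\kappa_{t+1}-\kappa_t|\le1$, in which every maximal run at a level $k$, except possibly the last run, has length at least $10r_k$. A path $Y$ *follows* the schedule if $Y_{t+1}=Y_t+\xi_{\kappa_t}(Y_t,t)$. Applying the speed limit to each run gives
$$|Y_t-Y_s|\le2V(t-s+r_j)\quad\text{if }\kappa\le j\text{ on }[s,t).\tag{2.2}$$
Also,
$$\text{if }\kappa_s\le j,\text{ the steps before time }s\text{ use only rows up to }s+2r_j.\tag{2.3}$$
Indeed, a step at a level $i\ge j+2$ is separated from time $s$ by a complete run at level $i-1$.

Fix $A\ge1$, on which constants may depend. Call a site $z$ *$j$-clear* if $D_j$ does not meet $z+[-Ar_j,Ar_j]\times[0,Ar_j]$.

Let one or two paths start from given sites at time $0$ and follow a schedule with $\kappa_0=k$. We allow $\kappa_t$ and the event $\{\tau\le t\}$ to be functions of the positions up to time $t$. Put $N_j=\#\{t\le\tau:\kappa_t\le j\}$. Let $H_j$ be the event that, at some time $t\in[10r_j,\tau]$ with $\kappa_t\le j$, one of the paths is at a site that is not $j$-clear. Define $H_j^0$ in the same way with $t<10r_j$.

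If $\kappa\le m\le\infty$ and none of the events $H_j,H^0_j$ with $j<m$ occurs, then the paths are paths of $\xi_m$ up to time $\tau$.

**Lemma 2.2.** *For every $j$,*
$$\mathbb P(H_j\mid\mathcal G_{r_k})\le C\,\frac{f_j}{r_j}\,\mathbb E[N_{j+2}\mid\mathcal G_{r_k}].$$
*The event $H_j^0$ is empty for $j<k$. For $j\ge k$ it forces $D_j$ to come within $Cr_j$ of a starting site, so that $\mathbb P(H_j^0)\le Cf_j$.*

**Proof.** Suppose that $H_j$ occurs at a time $t\in[ir_j,(i+1)r_j)$, and put $s=(i-7)r_j$. No complete run at level $j+1$ fits between $s$ and $t$, so $\kappa\le j+1$ on $[s,t]$. By (2.2), for one of the paths, $D_j$ meets
$$[Y_s-Cr_j,Y_s+Cr_j]\times[ir_j,(i+C)r_j].$$

By (2.3), the event $\{s\le\tau,\ \kappa_s\le j+1,\ Y_s=x\}$ belongs to $\mathcal G_{s+4r_j}$. For fixed $x$, the event that $D_j$ meets the corresponding box has probability at most $Cf_j$, and it uses only rows from $s+5r_j$ on. These rows lie above $r_k$. For $j\ge k$ this is because $i\ge10$, and for $j<k$ it is because $t\ge10r_k$.

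Thus each $i$ contributes at most $Cf_j\,\mathbb P(s\le\tau,\kappa_s\le j+1\mid\mathcal G_{r_k})$. On this last event $\kappa\le j+2$ throughout $(s-r_j,s]$. Summing over $i$ gives the first claim.

On $H_j^0$ we have $\kappa\le j+1$ on $[0,t]$, and (2.2) applies. If $j<k$, the first run is too long for $H_j^0$ to occur. ∎

The *rising schedule from level $b$* has $\kappa_t=b$ for $t<20r_b$, and $\kappa_t=j$ for $10r_j\le t<20r_j$ when $j>b$.

The *schedule descending to level $b$ at time $n$* is its time reversal on $[0,n)$, capped at the largest level $h\ge b$ with $20r_h\le n$ (or at $b$ if there is none). When approximating $\xi_m$ we also cap it at $m$. It satisfies
$$\kappa_t\le j<m\ \Longrightarrow\ n-t\le40r_j.\tag{2.4}$$

Given integers $a\ge0$ and $T\ge4r_b$, let $B$ be the event that all paths following the rising schedule from
$$[-(a+4V)r_b,(a+4V)r_b]\times\{4r_b\}$$
have met by time $T$. These paths use only rows above $2r_b$.

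**Lemma 2.3.** *Let $A=a+50V$.*

*(a) Suppose that $r_m\ge T$ and the origin is $j$-clear for $b\le j<m$. Then every $\xi_m$-path from $[-ar_b,ar_b]\times\{0\}$ agrees during $[4r_b,T]$ with one of the paths defining $B$.*

*(b) For every large $b$ there is a $T$ with $\mathbb P(B)\ge0.9$.*

**Proof.** In the rising schedule, $\kappa_t\le j$ means $t<20r_j$. By (2.2), at such times the scheduled paths from either window lie in $[-Ar_j,Ar_j]$. If the origin is $j$-clear, they therefore avoid $D_j$. This gives (a).

The origin is $j$-clear for all $j\ge b$ with probability at least $1-C\sum_{j\ge b}f_j$. In that case the paths defining $B$ are paths of $\xi$, and they eventually meet by (C). This gives (b). ∎

For a $\xi_m$-path $X$ from the origin, let the *state* $\omega_t$ consist of the labels in rows $t-r_m,\dots,t+r_m$, seen from $(X_t,t)$. It is a Markov chain in the filtration $(\mathcal G_{t+r_m})$, and $X_{t+1}-X_t$ is a function of $\omega_t$.

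**Lemma 2.4.** *There are $m_0$ and $c_0>0$ with the following property. For every $m\ge m_0$, the chains from any two initial states can be coupled so that, with probability at least $c_0$, they agree at all times $t\ge30r_m$.*

**Proof.** Take $a=0$, a large $b$, and $T$ as in Lemma 2.3. Let $r_m\ge T$. In each of the two systems, let $Y$ follow the schedule that spends $10r_j$ steps at level $j$, for $j=m,m-1,\dots,b+1$. It reaches level $b$ at a deterministic time $\tau<20r_m$.

Since $N_{j+2}\le Cr_j$, Lemma 2.2 shows that in each system
$$\mathbb P(H_j\text{ occurs for some }b\le j<m)\le C\sum_{j\ge b}f_j\le0.1,$$
whatever the initial state.

Use independent new labels in the two systems up to row $\tau+2r_b$. By (2.3) these determine the two endpoints $Y_\tau$. Above that row, use the same labels in both systems, as seen from the respective endpoints.

With probability at least $0.7$, no $H_j$ with $j<m$ occurs in either system and the common labels realize $B$. Then both $\xi_m$-paths pass through their endpoints, and both endpoints are $j$-clear for $b\le j<m$. By Lemma 2.3(a), at time $\tau+T$ the two paths have the same position relative to the common labels.

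The argument for Lemma 2.3(a) also shows that both paths continue to follow the rising schedule, capped at level $m$. This schedule uses only the common labels after time $\tau+4r_b$, so the paths stay together. Their states agree from time $30r_m$ on. ∎

**Lemma 2.5.** *There are $v\in\mathbb R$, $\sigma\ge0$ and, for $m\ge m_0$, analytic functions $\Lambda_m$ on $\{\lambda\in\mathbb C:|\lambda|\le c/r_m\}$ such that, uniformly in $t$ and in the initial state $\omega$,*
$$\mathbb E_\omega e^{\lambda X_t}=e^{t\Lambda_m(\lambda)}\big(1+O(r_m|\lambda|)\big).\tag{2.5}$$
*Moreover,*
$$\Lambda_m(\lambda)=v_m\lambda+\tfrac12\sigma_m^2\lambda^2+O(r_m|\lambda|^3),\qquad|v_m-v|\le\frac{C\varepsilon_m}{r_m},\qquad|\sigma_m^2-\sigma^2|\le C\varepsilon_m.$$

**Proof.** Enlarge the state to the rows within $2r_m$ of the current time, so that it serves for both $\xi_m$ and $\xi_{m+1}$. Let $n=60r_m$. On bounded functions with the supremum norm, define
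$$Q_\lambda g(\omega)=\mathbb E_\omega[e^{\lambda X_n}g(\omega_n)]$$
using $\xi_m$, and define $Q'_\lambda$ in the same way using $\xi_{m+1}$.

By Lemma 2.4, both $Q_0$ and $Q_0'$ contract oscillations by the factor $1-c_0$. For $Q_0$, apply that lemma after $r_m$ initial steps. By the speed limit, $\|Q_\lambda-Q_0\|\le Cr_m|\lambda|$ when $r_m|\lambda|\le1$, and likewise for $Q'_\lambda$.

The resolvent of $Q_0$ on the circles $|z-1|=c_0/4$ and $|z|=1-c_0/2$ is bounded in terms of $c_0$ alone. Analytic perturbation theory [K] therefore applies for $|\lambda|\le c/r_m$, with constants independent of $m$. It gives a simple eigenvalue $e^{n\Lambda_m(\lambda)}=1+O(r_m|\lambda|)$, whose spectral projection is $\Pi_\lambda=\Pi_0+O(r_m|\lambda|)$. It also gives
$$\|Q_\lambda^i(I-\Pi_\lambda)\|\le C(1-c_0/2)^i.$$
Write $t=in+u$ with $0\le u<n$, and apply $Q^i_\lambda$ to the function $\mathbb E_\omega e^{\lambda X_u}=1+O(r_m|\lambda|)$. This proves (2.5).

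The same argument applies to $Q'_\lambda$, with projection $\Pi'_\lambda$. Its eigenvalue is $e^{n\Lambda_{m+1}(\lambda)}$, because (2.5) determines the exponent.

The operators $Q_\lambda$ and $Q'_\lambda$ need not be close, since the initial state may place a point of $D_m$ next to the walker. However,
$$\|Q_\lambda(Q'_\lambda-Q_\lambda)\|\le Cf_m.$$
Indeed, the two evolutions being compared agree unless $D_m$ meets $[-120Vr_m,120Vr_m]\times[n,2n)$, and this event does not involve the initial state. Now
$$\Pi_\lambda Q_\lambda(Q'_\lambda-Q_\lambda)\Pi'_\lambda=e^{n\Lambda_m}\big(e^{n\Lambda_{m+1}}-e^{n\Lambda_m}\big)\Pi_\lambda\Pi'_\lambda,$$
and $\Pi_\lambda\Pi'_\lambda1$ is close to $1$. Hence
$$|\Lambda_{m+1}(\lambda)-\Lambda_m(\lambda)|\le Cf_m/r_m\qquad(|\lambda|\le c/r_m).$$

Put $v_m=\Lambda_m'(0)$ and $\sigma_m^2=\Lambda''_m(0)$. Cauchy's estimates give
$$|v_{m+1}-v_m|\le Cf_m,\qquad|\sigma^2_{m+1}-\sigma_m^2|\le Cr_mf_m.$$
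After halving $c$, they also show that the cubic remainders differ by at most $Cr_m^2f_m|\lambda|^3$. Summing over levels finishes the proof, since $\sum_{j<m}r_j^2f_j\le Cr_m$. ∎

**Corollary 2.6.** *Let $X$ be a $\xi_m$-path from the origin, $m\ge m_0$, and put $\bar X_t=X_t-v_mt$. The following hold uniformly in the initial state.*

*(a) For $d\ge r_m$ and $u>0$, we have $\mathbb P_\omega(\max_{t\le d^2}|\bar X_t|\ge ud)\le Ce^{-cu}$.*

*(b) Along any sequence with $d/r_m\to\infty$ and $\sigma_m\to\sigma'$, the process $\bar X_{\lfloor td^2\rfloor}/d$ converges to Brownian motion with variance $\sigma'^2$.*

**Proof.** Take $\lambda=\pm c/d$ with $c$ small. By Lemma 2.5, $\mathbb E_\omega e^{\lambda\bar X_t}$ lies between two positive constants for all $\omega$ and all $t\le d^2$. The strong Markov property at the first time when $\lambda\bar X_t\ge cu$ gives (a).

In (b), tightness follows from (a) and the Markov property. The finite-dimensional distributions converge by Lemma 2.5 with $\lambda=i\theta/d$. ∎

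Let $\Omega_L=\{(x,t):|x-vt|\le L,\ |t|\le L^2\}$. This set is covered by $C(L/r_j+1)(L^2/r_j+1)$ squares of side $r_j$. Hence, for $r_m\le L$,
$$\mathbb P(\xi\ne\xi_m\text{ somewhere in }\Omega_L)\le C(L/r_m)^3\varepsilon_m.\tag{2.6}$$
Fix levels $m(L)\to\infty$ with $L/r_{m(L)}\to\infty$ so slowly that the right side tends to $0$. For each fixed $M$, we then have $\xi=\xi_{m(L)}$ on $\Omega_{ML}$ with probability tending to $1$. In particular, a path of $\xi$ satisfies the invariance principle with velocity $v$ and variance $\sigma^2$.

**Lemma 2.7.** *We have $\sigma>0$.*

**Proof.** Let $\varphi_n(\theta)=\mathbb Ee^{i\theta X_n}$, where $X$ is the $\xi$-path from the origin. We first show that
$$|\varphi_{n+n'}(\theta)-\varphi_n(\theta)\varphi_{n'}(\theta)|\le C|\theta|^{1/4}\qquad\text{for all }n,n'\ge0.\tag{2.7}$$

We may assume that $\theta$ is small. Choose $k$ with $r_k\asymp|\theta|^{-1/2}$, and put $s=\lceil r_k^{3/2}\rceil$. Let $Y$ follow the schedule that descends to level $k$ at time $n$, stays there until time $n+s$, and then rises. Here $N_{j+2}\le Cr_j+s$. By Lemma 2.2, $Y$ differs from $X$ with probability at most
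$$C\sum_{j\ge k}f_j(1+s/r_j)\le Cr_k^{-1/2}.$$
The increment of $Y$ over $[n,n+s]$ is $O(s)$, and $|\theta|s\le C|\theta|^{1/4}$.

Let $Z=Y_{n+n'}-Y_{n+s}$, or $Z=0$ if $n'\le s$. This is a function of the level-$k$ state at time $n+s$ and of fresh labels. By Lemma 2.4, its conditional law given $\mathcal G_{n+r_k}$ is within $Ce^{-cs/r_k}$ in total variation of a law $\nu$ that does not depend on $n$. Since $Y_n$ is $\mathcal G_{n+r_k}$-measurable,
$$\varphi_{n+n'}(\theta)=\varphi_n(\theta)\hat\nu(\theta)+O(|\theta|^{1/4}).$$
Comparing with the case $n=0$ proves (2.7).

Put $u_n(\theta)=1-|\varphi_n(\theta)|^2$. For positive integers $M,N$, the inequality $1-\cos Mx\le M^2(1-\cos x)$ and (2.7) give
$$u_n(\theta/M)\ge\frac{u_n(\theta)}{M^2},\qquad u_{Nn}(\theta)\ge1-e^{-Nu_n(\theta)}-CN|\theta|^{1/4}.\tag{2.8}$$

Fix a small $\theta_0>0$. The paths from $(0,0)$ and $(1,0)$ meet by (C), so $(1-e^{i\theta_0})\varphi_n(\theta_0)\to0$. Thus there is an $n_0$ with
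$$u_{n_0}(\theta_0)\ge1/2.\tag{2.9}$$
Set $n_j=2^{15j}n_0$, $\theta_j=2^{-8j}\theta_0$ and $\alpha_j=u_{n_j}(\theta_j)$. By (2.8),
$$\alpha_{j+1}\ge1-e^{-\alpha_j/2}-C\theta_0^{1/4}4^{-j}.$$
If $C\theta_0^{1/4}\le1/32$, induction gives $\alpha_j\ge(2^{-j}+4^{-j})/4$. One more application of (2.8) yields
$$\liminf_ju_{2^jn_j}(\theta_j)\ge1-e^{-1/4}.$$
But $2^jn_j\theta_j^2=n_0\theta_0^2$. By the central limit theorem, the left side equals $1-e^{-\sigma^2n_0\theta_0^2}$. Hence $\sigma>0$. ∎

We increase $m_0$ so that $\sigma_m\ge\sigma/2$ for all $m\ge m_0$, and turn to pairs of paths.

**Lemma 2.8.** *Given $\mathcal G_{r_m}$, two $\xi_m$-paths started at time $0$ can be coupled with conditionally independent copies, up to the first time when their distance is at most $8Vr_m$.*

**Proof.** Give each copy its own labels above row $r_m$. By the speed limit, a path uses the labels in row $t+r_m+1$ only within distance $4Vr_m$ of its position at time $t$. That position is determined by lower rows.

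Build a common row $t+r_m+1$ by taking at each site the label of the copy that is nearer at time $t$. The resulting labels are i.i.d. Both copies are paths in this common environment until they come within $8Vr_m$ of each other. ∎

**Lemma 2.9.** *There are $m_1$ and a function $\gamma$, with $\gamma(K)\to0$ as $K\to\infty$, such that the following holds for $m_1\le m<\infty$ and $d\ge r_m$. Given $\mathcal G_{r_m}$, two $\xi_m$-paths started at time $0$ at distance at most $d$ meet by time $Kd^2$ with probability at least $1-\gamma(K)$.*

**Proof.** *Step 1.* We find $a$, $K_1$ and $c>0$ such that, for all large $m$, paths at distance at most $ar_m$ meet by time $K_1r_m^2$ with probability at least $c$.

Let the pair follow a schedule made of stages, the first of which is at level $m$. A stage at level $k$ begins at distance at most $ar_k$. It runs for $10r_k$ steps, after which the distance is at most $(a+20V)r_k$. From then on it ends as soon as one of the following happens.

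- The distance is at most $ar_k/2$. The next level is then $k-1$.
- The distance exceeds $(2a-2V)r_k$, or the stage has lasted $K_0r_k^2$ steps. The next level is then $k+1$.

For $a\ge22V$, the next stage again begins at an admissible distance.

Brownian motion started at $1$ hits $1/2$ before $2$ with probability $2/3$. So by (2.3), Lemma 2.8 and Corollary 2.6(b), we can fix $a$ and $K_0$ such that every stage at a level $k\ge m_0$ ends downwards with conditional probability at least $3/5$.

Let $m_0\le b<m$. Stop at the time $\tau$ when level $b$ is reached, or when a stage at level $m$ ends upwards. In the second case we declare failure. Comparison with a biased random walk shows that level $b$ is reached with probability at least $1/3$, and that the expected number of stages at each level is bounded. Hence
$$\mathbb E[N_j\mid\mathcal G_{r_m}]\le Cr_j^2,\qquad\mathbb E[\tau\mid\mathcal G_{r_m}]\le Cr_m^2,$$
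with $C$ independent of $b$ and $m$. By Lemma 2.2 with $A=a+50V$,
$$\sum_{b\le j<m}\mathbb P(H_j\mid\mathcal G_{r_m})\le C\sum_{j\ge b}r_jf_j=C\varepsilon_b.$$

Fix $b$ so large that this is at most $1/20$ and Lemma 2.3(b) applies. Let $r_m\ge T$. For a suitable $K_1$, we have $\tau+T\le K_1r_m^2$ except with probability $1/20$. When level $b$ is reached, the rows above $\tau+2r_b$ are fresh by (2.3). So the event $B$, translated to the position of the first path at time $\tau$, fails with probability at most $1/10$.

With probability at least $1/3-1/5$, level $b$ is reached and none of these exceptions occurs. The scheduled paths are then $\xi_m$-paths up to time $\tau$. They end within $ar_b$ of each other, and the first endpoint is $j$-clear for $b\le j<m$. By Lemma 2.3(a), the $\xi_m$-paths meet by time $\tau+T$.

*Step 2.* Start at distance at most $d$. By Corollary 2.6(b), if $K_2$ is large, independent copies exchange order by time $K_2d^2$ with probability at least $1/2$. Their steps are bounded by $Vr_m$, so Lemma 2.8 shows that the actual paths then come within $ar_m$. By Step 1, the paths meet by time $K_3d^2$ with probability at least $c/2$, where $K_3=K_1+K_2$.

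By Corollary 2.6(a), their distance at that time is at most $ud$, except with a probability that tends to $0$ as $u\to\infty$, uniformly in $m$ and $d$. We may repeat the attempt with $ud$ in place of $d$. After $N$ attempts the probability of failure is at most $(1-c/2)^N+N\,o_u(1)$, and the time used is at most $C(N,u)d^2$. Choose first $N$ and then $u$ large. ∎

Let $\mathcal A$ be the set of positions at time $n$ of the $\xi_m$-paths started at time $0$. Its density $\rho_m(n)$ is nonincreasing in $n$. We will use the mass transport principle in the following form: the image of a stationary set under the flow has at most the density of the set.

**Lemma 2.10.** *There is a $C$ such that $\rho_m(n)\le C/\sqrt n$ for all $n\ge1$ and all $m_1\le m\le\infty$.*

**Proof.** Let $m_1\le k<m$. Define $\tilde{\mathcal A}$ like $\mathcal A$, using the schedule that descends to level $k$ at time $n$. It is $\mathcal G_{n+r_k}$-measurable. Call $x$ *spoiled* if, for some $j\ge k$, the set $D_j$ comes within $C_1r_j$ of $(x,n)$. For a large constant $C_1$ the following hold.

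**(i)** Spoiled points have density at most $C\varepsilon_k/r_k$, and $\mathcal A$ agrees with $\tilde{\mathcal A}$ at all other points.

**(ii)** Let $|x-y|\le r_k$ and $K\ge1$. Given $\mathcal G_{n+r_k}$, with probability at least $1-\gamma(K)-CK\varepsilon_k$, either $x$ is spoiled or the $\xi_m$-paths from $(x,n)$ and $(y,n)$ meet within $Kr_k^2$ steps.

The density bound in (i) is a union bound. Suppose that $x$ belongs to exactly one of the two sets. On a path leading to $(x,n)$, take the last site $z=(y,t)$ where the two rules give different arrows. Let $j$ be the largest level in $[\kappa_t,m)$ with $z\in D_j$. Both arrows at $z$ have size at most $Vr_{j+1}$, and after $z$ the path follows the schedule. By (2.2) and (2.4), $z$ is within $Cr_j$ of $(x,n)$. So $x$ is spoiled.

For (ii), apply Lemma 2.9 to the $\xi_k$-paths, and Lemma 2.2 to the constant schedule of level $k$. The events $H_j$ have total conditional probability at most $C\sum_{j\ge k}f_jKr_k^2/r_j\le CK\varepsilon_k$. Each event $H_j^0$ implies that $x$ is spoiled.

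If $k\ge m$, then (i) and (ii) hold with $\tilde{\mathcal A}=\mathcal A$, with no spoiled points, and with conditioning on $\mathcal G_{n+r_m}$.

Fix $K$, and then $k_1$, so that for $k\ge k_1$ the probability in (ii) is at least $0.8$ and spoiled points have density at most $1/r_k$. In each interval $[ir_k,(i+1)r_k)$, pair off consecutive points of $\tilde{\mathcal A}$, leaving at most one point unpaired. The mean number of pairs per interval that lie in $\mathcal A$ and merge within $Kr_k^2$ steps is at least $0.4(r_k\rho_m(n)-2)-1$. Therefore
$$\rho_m(n)\ge20/r_k\quad\Longrightarrow\quad\rho_m(n+Kr_k^2)\le\tfrac34\rho_m(n).$$
The density falls below $20/r_{k_1}$ in bounded time. It then passes from $20/r_{k-1}$ to $20/r_k$ within $3Kr_k^2$ further steps. Summing these times proves the lemma. ∎

# 3. Proof of the Main Result

We take $v$ and $\sigma$ from Lemma 2.5, and verify (T), (I) and (E).

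## 3.1 Almost sure pre-compactness

Since $\mathbb P(|\xi(0)|>Vr_k)\le\sum_{j\ge k}f_j$, we have $\mathbb E|\xi(0)|<\infty$. Almost surely, only finitely many edges meet any bounded set. The rescaled paths are therefore equicontinuous after compactification, as in [S, Section 3.1]. Thus $\mathcal X_L\in\mathcal H$.

## 3.2 Verification of (T)

The *oscillation* of a path segment means the oscillation of $X_t-vt$.

**Lemma 3.1.** *For $0<\delta<1/2$, the probability that some $\xi$-path segment in $\Omega_L$ of duration at most $\delta^2L^2$ has oscillation greater than $C\delta L\log(1/\delta)$ is at most $C\delta+o(1)$ as $L\to\infty$.*

**Proof.** Choose $k$ with $\delta L\le r_k<2\delta L$. By (2.6), we may replace $\xi$ by $\xi_k$. Put
$$k_i=k-2i,\qquad R_i=r_{k_i}=4^{-i}r_k,\qquad n_i=4^{-7i}r_k^2.$$
Let $I$ be the first index with $n_I\le R_I$. Then $R_I\ge cr_k^{5/6}$, so $k_I\to\infty$.

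Let $T_i$ be the largest oscillation of a $\xi_{k_i}$-path segment in $\Omega_L$ of duration at most $n_i$. The speed limit gives $T_I\le CR_I$. For $i<I$ we bound $T_i$ in terms of $T_{i+1}$.

*Discrepancies are isolated.* The fields $\xi_{k_i}$ and $\xi_{k_{i+1}}$ agree off $E_i=D_{k_i-2}\cup D_{k_i-1}$. This set meets a given square of side $R_i$ with probability at most $C\varepsilon_{k_I}/R_i$, independently for squares more than $2R_i$ apart. Consider the event that two points of $E_i\cap\Omega_L$ are more than $5R_i$ apart, but within $n_{i+1}$ of each other in time. Its probability is at most
$$C\,\frac{L^3}{R_i^2}\cdot\frac{Ln_i}{R_i^2}\cdot\frac{\varepsilon_{k_I}^2}{R_i^2}\le C\delta^{-4}\varepsilon_{k_I}^24^{-i}.$$
The sum over $i$ tends to $0$, so we may assume that none of these events occurs.

A $\xi_{k_i}$-segment in $\Omega_L$ of duration at most $n_{i+1}$ then visits $E_i$ only during one time interval of length at most $5R_i$. Before and after that interval it is a $\xi_{k_{i+1}}$-segment. Its oscillation is thus at most $2T_{i+1}+CR_i$.

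*Old paths are few.* Call the multiples of $n_{i+1}/2$ grid times. Mark each site of $\Omega_L$ at a grid time $t$ that is reached by a $\xi_{k_i}$-path from the previous grid time. By Lemma 2.10, the mean number of marked sites is at most
$$CL^3n_{i+1}^{-3/2}\le C\delta^{-3}4^{11i}.$$
The marks at time $t$ are $\mathcal G_{t+R_i}$-measurable. Also $n_i\le R_i^2$ and $|v_{k_i}-v|R_i^2\le CR_i$. By Corollary 2.6(a), except with probability $C\delta2^{-i}$, the paths from all marked sites oscillate by at most $CR_i(i+\log(1/\delta))$ during their next $n_i$ steps.

Every segment longer than $n_{i+1}$ reaches a marked site within its first $n_{i+1}$ steps. So, except with probability $C\delta+o(1)$,
$$T_i\le2T_{i+1}+CR_i\big(i+\log(1/\delta)\big)\qquad\text{for all }i<I.$$
Since $2^iR_i=2^{-i}r_k$, iteration gives $T_0\le Cr_k\log(1/\delta)$. ∎

We must also exclude long jumps from far away. Fix $M,\eta>0$. For $i\ge0$, choose $k$ maximal with $Vr_k\le\eta2^iL$. The probability that $\xi\ne\xi_k$ somewhere in $\{|x-vt|\le2^iL,\ |t|\le M^2L^2\}$ is at most
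$$C(M,\eta)\sum_{j\ge k}f_j(L^2/r_j+1)\le C(M,\eta)\,\varepsilon_k2^{-i}.$$
Sum over $i$. With probability tending to $1$, every arrow at a rescaled position $(x,t)$ with $|t|\le M^2$ has rescaled length at most $C\eta\max(1,|x|)$.

Now apply Lemma 3.1 with $ML$ in place of $L$. In rescaled units, $\Omega_{ML}$ is the box $\{|x|\le M/\sigma,\ |t|\le M^2\}$. Take first $\delta=\sqrt{2N+5}/M$ with $M$ large. With high probability, segments in this box of duration at most $2N+5$ oscillate by at most $C\sqrt{2N+5}\,\log M<M/(4\sigma)$.

By the bound on jumps, a path that joins $\{|x|\le N\}$ and $\{|x|\ge M/(2\sigma)\}$ within the time window would contain a segment in the box with larger oscillation. This gives the first part of (T), with $N'=\lceil M/(2\sigma)\rceil+1$. The second part follows by keeping $M$ fixed and taking $\delta$ small.

## 3.3 Verification of (I)

By (2.6) and Corollary 2.6(a), we may use the field $\xi_m$ with $m=m(L)$. The paths from $\Gamma$ are tight. Let $(B^1,\dots,B^p)$ be a subsequential limit.

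All paths up to lattice time $t$ are $\mathcal G_{t+r_m}$-measurable, and Corollary 2.6(b) is uniform in the state. So each $B^i$ is a standard Brownian motion in the joint filtration.

Consider two of the paths, from the later of their starting times. Since $r_m=o(L)$, Lemma 2.8 shows that their limits move as independent Brownian motions until they meet. Next apply Lemma 2.9 at the first time when the discrete paths are within $\eta L$ of each other, and let $\eta\to0$. This shows that the limits stay together after meeting, and that the rescaled coalescence time converges to the Brownian meeting time $\tau_{ij}$.

Hence $\langle B^i,B^j\rangle_t=(t-\tau_{ij})^+$ for every pair. Apply Lévy's characterization between successive starting and meeting times. It identifies the limit as a system of coalescing Brownian motions. This reduction to pairs is standard; compare [BGS].

## 3.4 Verification of (E)

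Given a small $\epsilon$, take an integer $N\ge1/\epsilon$. Choose $N'$ and $\delta\le\epsilon$ as in (T), with $N'$ and $1/\delta$ integers. Put
$$\Gamma=\big(\eta\mathbb Z\cap[-N',N']\big)\times\big(\delta\mathbb Z\cap[-N-1,N+1]\big),$$
where $1/\eta$ is a large integer. Let $m=m(L)$.

At each time $s$ of this grid, consider the sites in $[-N',N']$ that are reached by $\xi_m$-paths from time $s-\delta/2$. By Lemma 2.10, their total mean number is bounded uniformly in $L$ and $\eta$. They are determined by the labels up to $r_m$ rows above time $s$.

By Lemma 2.9, we can therefore fix $\eta$ so that, for large $L$ and with probability at least $1-\epsilon$, the path from every such site merges by time $s+\delta$ with the path from the nearest point of $\Gamma$. Assume this event and the event in (T). Assume also that $\xi=\xi_m$ on a fixed rescaled box containing $[-N'-2,N'+2]\times[-N-2,N+2]$.

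Let $\pi$ be any rescaled lattice path, with starting time $t_0$. Times outside $[-N,N]$ contribute at most $2\epsilon$ to its distance from any other path.

If $t_0>N$, the extension of $\pi$ is constant on $[-N,N]$. So $\pi$ is within $C\epsilon$ of a path from $\Gamma$ started at time $N+1$.

Otherwise, choose a grid time $s$ with $s-\max(t_0,-N-1)\in[\delta,2\delta]$. There are two cases.

- If $|\pi(s)|>N'$, compare $\pi$ with the path from $(\pm N',s)$ on the same side. By (T), both stay on that side of $[-N,N]$ throughout the time interval $[-N,N]$.
- If $|\pi(s)|\le N'$, then by (T) the point $\pi(s)$ is one of the sites considered above. So $\pi$ coincides with a path from $\Gamma$ after time $s+\delta$. At earlier times in $[-N,N]$, both are within $C\epsilon$ of $\pi(s)$.

In each case $\pi$ is within $C\epsilon$ of $\mathcal X_L(\Gamma)$, with an absolute constant $C$. This proves (E), and with it Theorem 1.1. ∎

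# 4. Further Results

## 4.1 Weak noise forces coalescence

Let $\zeta$ be a field and let $0<p\le1$. Independently at each site, with probability $p$, replace $\zeta(z)$ by a uniform element of $\{0,1\}$. Call the resulting field $\xi$.

**Theorem 4.1.** *If $\zeta$ satisfies (L), then for every $p>0$ the field $\xi$ satisfies (C) and the conclusion of Theorem 1.1.*

**Proof.** Apply Lemma 2.1 to $\zeta$, and let $\xi_k$ be $\zeta_k$ with the same replacements. Paths of $\xi_k$ are loose paths of $\zeta_k$, so they obey the speed limit. We keep the sets $D_k$ of $\zeta$, which do not depend on the noise.

Condition (C) was used only in Lemma 2.3(b) and in (2.9). We replace both uses.

Put $w=(a+4V)r_b$ and $T=4r_b+2w$. In place of $B$, use the event that every site of $[-w,w]\times[4r_b,T)$ is replaced, by $0$ in the column $x=w$ and by $1$ elsewhere. This event has positive probability, and it drives all the paths defining $B$ to $(w,T)$.

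In Lemmas 2.4 and 2.9, the other requirements concern only the sets $D_j$ and the scheduled paths up to time $\tau$. They do not involve the noise after time $\tau$. The probability of success is therefore the product of two positive constants, neither of which depends on $m$. So Lemma 2.4 remains valid, and so does Lemma 2.9 once we know that $\sigma>0$.

It remains to prove (2.9). The noise read by a single path is an i.i.d. sequence independent of the labels of $\zeta$. So we may let it depend on time only. Condition on the set of replacement times, and let $[s,s+4r_k)$ be the first interval of $4r_k$ consecutive replacement times. It ends before time $n$ with probability tending to $1$ as $n\to\infty$.

Let $Y$ follow the schedule that descends to level $k$ at time $s$, stays there until $s+4r_k$, and then rises. The proof of Lemma 2.2 applies conditionally on the noise. So $Y$ differs from the true path with probability at most $C\sum_{j\ge k}f_j$.

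The position $Y_s$ uses rows up to $s+r_k$, and the steps after time $s+4r_k$ use rows from $s+3r_k$ on. By translation invariance, the increments of $Y$ before, during and after the interval are independent. The middle one is binomial. Hence
$$\limsup_n|\varphi_n(\theta_0)|\le|\cos(\theta_0/2)|^{4r_k}+C\sum_{j\ge k}f_j.$$
Letting $k\to\infty$ gives (2.9).

The rest of Chapters 2 and 3 now applies. In particular, by Section 3.3, two fixed paths meet by time $L^2$ with probability tending to $1$. This is (C). ∎

## 4.2 Density of paths and survival in the voter model

Let $\rho(n)=\rho_\infty(n)$ be the density at time $n$ of the paths started at time $0$. It is also the probability that the opinion of a given individual survives for $n$ generations in the dual voter model. The following theorem extends the asymptotics obtained for independent arrows in [BG] and [S].

**Theorem 4.2.** *Under the hypotheses of Theorem 1.1 or Theorem 4.1,*
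$$\rho(n)\sim\frac1{\sigma\sqrt{\pi n}}\qquad\text{as }n\to\infty.$$

**Proof.** Take $L=\sqrt n$ and realize the convergence $\mathcal X_L\to\mathcal W$ almost surely. Each path of $\mathcal W$ started before time $-\delta$ is a limit of lattice paths started before time $0$. Count distinct positions in $(0,1)$ at time $1$. Fatou's lemma gives
$$\liminf_n\sigma\sqrt n\,\rho(n)\ge\frac1{\sqrt{\pi(1+\delta)}}.$$

For the upper bound, put $t=\lfloor\delta n\rfloor$ with $\delta<1/2$, and choose $k$ with $\eta\sqrt n\le r_k<2\eta\sqrt n$. Use (i) and (ii) from the proof of Lemma 2.10 at time $t$, with $m=\infty$ and $K=\lfloor1/(8\eta^2)\rfloor$. Pair each point of $\tilde{\mathcal A}$ with a nearest point of $r_k\mathbb Z$. The points of $\mathcal A$ that have not merged by time $n$ with a path from $r_k\mathbb Z\times\{t\}$ then have density at most
$$\frac{C\gamma(K)}{\sqrt{\delta n}}+o(n^{-1/2}).$$

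The paths from $r_k\mathbb Z\times\{t\}$ occupy at time $n$ a set of density at most $q/r_k$, where $q$ is the probability that two neighbouring ones have not met. Indeed, the number of distinct endpoints of a block of consecutive paths is at most one plus the number of its unmerged neighbouring pairs. By Section 3.3 and the reflection principle,
$$q\le\frac{r_k}{\sigma\sqrt{\pi(n-t)}}+o(1).$$
Therefore
$$\limsup_n\sigma\sqrt n\,\rho(n)\le\frac1{\sqrt{\pi(1-\delta)}}+\frac{C\gamma(K)}{\sqrt\delta}.$$
Let $\eta\to0$, and then let $\delta\to0$ in both bounds. ∎

# Bibliography

[A] R. Arratia, *Coalescing Brownian motions on the line*, Ph.D. thesis, University of Wisconsin, 1979; and *Coalescing Brownian motions and the voter model on $\mathbb Z$*, unpublished manuscript, 1981.

[ABBT] J. Allasia, R. Baldasso, O. Blondel and A. Teixeira, Random Markov property for random walks in random environments, arXiv:2409.12515.

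[BG] M. Bramson and D. Griffeath, Asymptotics for interacting particle systems on $\mathbb Z^d$, *Z. Wahrsch. Verw. Gebiete* 53 (1980).

[BGS] M. Birkner, N. Gantert and S. Steiber, Coalescing directed random walks on the backbone of a 1+1-dimensional oriented percolation cluster converge to the Brownian web, arXiv:1812.03733.

[BHT] O. Blondel, M. Hilário and A. Teixeira, Random walks on dynamical random environments with nonuniform mixing, *Ann. Probab.* 48 (2020).

[BMSV] S. Belhaouari, T. Mountford, R. Sun and G. Valle, Convergence results and sharp estimates for the voter model interfaces, *Electron. J. Probab.* 11 (2006).

[CSST] D. Coupier, K. Saha, A. Sarkar and V. C. Tran, The 2d-directed spanning forest converges to the Brownian web, *Ann. Probab.* 49 (2021).

[CV] C. Coletti and G. Valle, Convergence to the Brownian web for a generalization of the drainage network model, arXiv:1109.3517.

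[FINR] L. R. G. Fontes, M. Isopi, C. M. Newman and K. Ravishankar, The Brownian web: characterization and convergence, *Ann. Probab.* 32 (2004).

[HSS] F. den Hollander, R. dos Santos and V. Sidoravicius, Law of large numbers for non-elliptic random walks in dynamic random environments, arXiv:1103.2805.

[K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966, Chapter VII.

[N] S. V. Nagaev, Some limit theorems for stationary Markov chains, *Theory Probab. Appl.* 2 (1957).

[NRS] C. M. Newman, K. Ravishankar and R. Sun, Convergence of coalescing nonsimple random walks to the Brownian web, *Electron. J. Probab.* 10 (2005).

[S] R. Sun, *Convergence of Coalescing Nonsimple Random Walks to the Brownian Web*, Ph.D. thesis, New York University, 2005, arXiv:math/0501141.

[SS] A. Sarkar and R. Sun, Brownian web in the scaling limit of supercritical oriented percolation in dimension 1+1, *Electron. J. Probab.* 18 (2013).

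[SSS] E. Schertzer, R. Sun and J. M. Swart, The Brownian web, the Brownian net, and their universality, arXiv:1506.00724.

[TW] B. Tóth and W. Werner, The true self-repelling motion, *Probab. Theory Related Fields* 111 (1998).
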